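# The large-N limit of the spectral gap of Kac's collision process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carlen, Carvalho and Loss proved that the spectral gap of the three-dimensional hard-sphere Kac process is bounded below uniformly in the number $N$ of particles. We show that it equals the gap of the linearized Boltzmann operator up to an error $O(1/N)$. More generally, we identify the limit, at this rate, for every cutoff kernel $|v-w|^\gamma b(\cos\theta)$ with $\gamma\ge0$, in every dimension $d\ge2$. For kernels with an angular singularity of order $2s$, including Landau collisions, we identify the limit when $\gamma+2s>0$. For every real $\gamma$ we prove that the gap has exact order $N^{\min(0,\gamma/2+s)}$.

## 1. Introduction

### The model

Fix $d\ge2$. For $N\ge2$ let
$$V=\Big\{v\in(\mathbb R^d)^N:\sum v_i=0\Big\},\qquad \mathcal S_N=\Big\{v\in V:\sum|v_i|^2=N\Big\}.$$
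Let $\sigma_N$ be the uniform probability measure on $\mathcal S_N$. Let $M$ be the centred Gaussian measure on $\mathbb R^d$ with covariance $I/d$.

For a pair of velocities $(v,w)$ put $x=(v+w)/2$, $z=v-w$ and $\omega=z/|z|$. A collision keeps $x$ and $|z|$ fixed and changes $\omega$. Let $\Pi_\ell$ be the projection onto spherical harmonics of degree $\ell$ in $\omega$. The pair operator is
$$h=|z|^\gamma\sum_{\ell\ge1}\mu_\ell\Pi_\ell,\qquad\gamma\in\mathbb R.$$
We assume one of the following.

**(C) Cutoff.** $h=|z|^\gamma(1-G)$, where $GF(\omega)=\int b(\omega\cdot\omega')F(\omega')\,d\omega'$, the function $b$ is nonnegative, and $G1=1$. Here we set $s=0$. By the Funk–Hecke formula $G=\sum\hat b_\ell\Pi_\ell$, with $|\hat b_\ell|<1$ for $\ell\ge1$ and $\hat b_\ell\to0$. Thus $\mu_\ell=1-\hat b_\ell\asymp1$.

**(NC) Non-cutoff.** $\mu_\ell\asymp\ell^{2s}$ for some $s\in(0,1]$. This covers the usual Boltzmann kernels with $b(\cos\theta)\sin^{d-2}\theta\asymp\theta^{-1-2s}$ near $0$, $s<1$. It also covers Landau collisions, for which $\mu_\ell=\ell(\ell+d-2)$.

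Write $h_{ij}$ for $h$ acting on $(v_i,v_j)$. The Kac generator is $-H_N$, where $H_N$ is the operator of the closed form
$$\mathcal E_N(f)=\frac2{N-1}\sum_{i<j}\|h_{ij}^{1/2}f\|^2_{L^2(\sigma_N)}.$$
All forms are taken on their maximal domains. Let $\Delta_N$ be the infimum of $\mathcal E_N(f)$ over unit vectors of mean zero. Let $\Delta_N^{\rm sym}\ge\Delta_N$ be the same infimum over permutation-symmetric $f$. Both are finite, since smooth functions vanishing near the sets $\{v_i=v_j\}$ have finite energy. The normalization is that of [CCL20], where $\gamma$ is called $\alpha$.

Two one-particle quantities will describe the limit. Write $\phi_i=\phi(v_i)$ and $Q(F)=\|h^{1/2}F\|^2_{L^2(M\otimes M)}$. Define
$$\begin{aligned}
q_B(\phi)&=Q(\phi_1+\phi_2),&\mathcal H_B&=\{1,v,|v|^2\}^\perp\subset L^2(M),\\
q_T(\phi)&=2Q(\phi_1),&\mathcal H_T&=\{1\}^\perp\subset L^2(M).
\end{aligned}$$
For $\#\in\{B,T\}$ let $\lambda_\#$ be the infimum of $q_\#$ over unit vectors of $\mathcal H_\#$. Then $\lambda_B$ is the gap of the **linearized Boltzmann (or Landau) operator**, and $\lambda_T$ is the gap for a **tagged particle** in a Maxwellian bath.

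### Previous results

For Kac's one-dimensional model with constant rates, Janvresse [J] proved a uniform gap, and Carlen, Carvalho and Loss [CCL03] computed it. The best results I know for the model above are these.

* **Uniform gap.** Carlen, Carvalho and Loss [CCL20] proved $\inf_N\Delta_N>0$ for $d=3$, $0\le\gamma\le2$ and $b$ continuous and even.
* **Constant rates.** For $d=3$ and $\gamma=0$, Carlen, Geronimo and Loss [CGL] computed $\Delta_N$ under conditions on $b$. For $b=1$ and $N\ge3$ they found $\Delta_N=\frac23\frac N{N-1}$.
* **Coulomb collisions.** Kiessling and Lancellotti [KL] gave evidence that the gap vanishes as $N\to\infty$ for Landau–Coulomb collisions.

For a one-dimensional model with velocity-dependent rates, [CCL14] proves a uniform gap and the one-sided bound $\limsup\Delta_N^{\rm sym}\le\lambda_B$. Uniform gaps for related energy exchange models are proved in [S] and [CPT]. None of these works identifies the limit when the rates depend on the velocities. For the linearized non-cutoff Boltzmann operator itself, the threshold for a gap is $\gamma+2s\ge0$ [MS, GS].

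### New results

**Theorem 1.** Assume (C) and $\gamma\ge0$. Then $\lambda_B,\lambda_T>0$, and there is $C$ such that for all $N\ge2$
$$|\Delta_N^{\rm sym}-\lambda_B|\le\frac CN,\qquad|\Delta_N-\min(\lambda_B,\lambda_T)|\le\frac CN.$$

The formula from [CGL] shows that the rate $1/N$ cannot be improved in general.

**Theorem 2.** For hard spheres ($d=3$, $\gamma=1$, $b=1$) one has $\lambda_B<\lambda_T$. Hence $\Delta_N=\lambda_B+O(1/N)$, with no symmetry restriction.

**Theorem 3.**

(a) Assume (C) or (NC), and let $\gamma\in\mathbb R$. There are $c,C>0$ such that for all $N\ge2$
$$cN^{\min(0,\gamma/2+s)}\le\Delta_N\le\Delta_N^{\rm sym}\le CN^{\min(0,\gamma/2+s)}.$$
In particular, Kac's conjecture $\inf_N\Delta_N>0$ holds if and only if $\gamma+2s\ge0$.

(b) Assume (NC) and $\gamma+2s>0$. Then $\Delta_N^{\rm sym}\to\lambda_B$ and $\Delta_N\to\min(\lambda_B,\lambda_T)$.

For Landau–Coulomb collisions ($d=3$, $\gamma=-3$, $s=1$) this gives $\Delta_N\asymp N^{-1/2}$.

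The constants $c,C$ are not computed, and some of them come from compactness arguments. On the borderline $\gamma=-2s<0$ we prove the uniform gap but do not identify the limit.

### Method

Take an almost-eigenfunction at the gap. If its one-particle marginals are small, the recursion of [CCL20] shows that the gap grows by a factor $1+\eta/N$ between $N-1$ and $N$. This cannot happen for all large $N$. If they are not small, they approximately solve a one-particle eigenvalue equation.

A dichotomy of this kind was used for $\gamma=0$ in [CGL], where it relies on finite-dimensional invariant subspaces. We replace those subspaces by estimates on the Hoeffding decomposition of the marginals, in the spirit of [BGS].

### Notation

Constants, and the meaning of "large $N$", depend only on $d$ and $h$ unless indicated otherwise. We write $F_{ij}=F(v_i,v_j)$, and $E_j$ for integration of $v_j$ against $M$. We put $\theta=1$ if $\#=B$ and $\theta=0$ if $\#=T$, so that
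$$q_\#(\phi)=(2-\theta)\,Q(\phi_1+\theta\phi_2).$$

Let $P_I$ be the conditional expectation under $\sigma_N$ given $(v_i)_{i\in I}$. For $|I|\le N-2$ it is the average over the orthogonal group $O(V_I)$, where $V_I=\{v\in V:v_i=0\text{ for }i\in I\}$. It commutes with $h_{ij}$ when $i,j\in I$, and $P_Ih_{ij}=0$ when $i,j\notin I$.

## 2. Five lemmas

Let $\rho_k$ be the density of the law of $(v_1,\dots,v_k)$ under $\sigma_N$ with respect to $M^{\otimes k}$. Put $t=\sum_{i\le k}|v_i|^2$ and $p=\sum_{i\le k}v_i$. Estimates of the following type are classical; see [DF].

**Lemma 1.** Let $N$ be large and $1\le k\le N/2$. Then $\rho_k$ depends only on $(t,p)$, and $\rho_k\le1+Ck/N$. For $k=1,2$,
$$\rho_k=c_{N,k}(1+A_k/N)+O\big((1+t)^4N^{-2}\big),$$
where $c_{N,k}=1+O(1/N)$ is a constant and $A_k$ is a fixed linear combination of $t,t^2,|p|^2$. In particular $|\rho_k-1|\le C(1+t)^2/N$ for $k=1,2$.

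*Proof.* The projection of $v$ onto the orthogonal complement of $V_{\{1,\dots,k\}}$ has squared length $S=t+|p|^2/(N-k)$. Put $a=dN/2$ and $r=d(N-k-1)/2-1$. The formula for projections of the uniform measure on a sphere gives
$$\rho_k=c_{N,k}(1-S/N)_+^r\,e^{dt/2},\qquad c_{N,k}=\Big(\frac N{N-k}\Big)^{d/2}\frac{\Gamma(a-d/2)}{\Gamma(r+1)\,a^{dk/2}}.$$
Use $t\le S$, maximize over $S$, and apply Stirling's formula:
$$\rho_k\le c_{N,k}(r/a)^re^{a-r}=\Big(\frac N{N-k}\Big)^{d/2}\Big(\frac ar\Big)^{1/2}(1+O(1/N))\le1+\frac{Ck}N.$$

For $k=1,2$ and $t\le\sqrt N$, Taylor expansion of the logarithm gives the claim, with $A_k=(a-r)t-\frac d4t^2-\frac d2|p|^2$. For $t>\sqrt N$ the error term dominates all the other terms. ∎

For $f\in L^2(\sigma_N)$ and $|I|\le N/2$, let $U_I[f]=\rho_{|I|}P_If$. This is the density, with respect to $M^{\otimes I}$, of the $I$-marginal of $f\sigma_N$. Put
$$W_I[f]=\prod_{i\in I}(1-E_i)\,U_I[f].$$
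Norms of these functions are Gaussian $L^2$ norms.

**Lemma 2.** For large $N$,
$$U_I=\sum_{J\subset I}W_J,\qquad\|U_I\|\le C\|f\|,\qquad\sum_{|J|\le3}\|W_J\|^2\le C\|f\|^2.$$

*Proof.* Since $E_iU_I=U_{I\setminus\{i\}}$, the first identity is the Hoeffding decomposition, whose terms are orthogonal. Therefore
$$\sum_{J\subset I}\|W_J\|^2=\|U_I\|^2=\int\rho_{|I|}(P_If)^2d\sigma_N\le C\|f\|^2.$$
Average over all $I$ of size $\lfloor N/2\rfloor$. Each $J$ with $|J|\le3$ lies in a proportion of these sets that is bounded below. ∎

The next proof follows the approach to Brascamp–Lieb inequalities in [CLL, BCLM].

**Lemma 3.** If $N\ge4$ and $f$ has mean zero, then $\sum_{i<j}\|P_{ij}f\|^2\le2N\|f\|^2$.

*Proof.* Each $P_{ij}$ preserves the spaces of spherical harmonics on $\mathcal S_N$, so we may assume that $f$ lies in one of them. Let $\Omega f=v\otimes\nabla f-\nabla f\otimes v$, a skew matrix on $V$. On our space of harmonics, $\langle\Omega f,\Omega g\rangle=\kappa\langle f,g\rangle$ for some $\kappa>0$.

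Let $\pi=\pi_{ij}$ project $V$ onto the orthogonal complement of $V_{\{i,j\}}$, and let $g=P_{ij}f$. The invariance of $g$ gives $(1-\pi)(\Omega g)(1-\pi)=0$. Every skew matrix $A$ satisfies $|A-(1-\pi)A(1-\pi)|^2\le2|\pi A|^2$ in Hilbert–Schmidt norm. Hence
$$\kappa\|g\|^2=\langle\Omega f,\Omega g\rangle\le\sqrt{2\kappa}\,\|\pi\Omega f\|\,\|g\|,$$
so $\kappa\|P_{ij}f\|^2\le2\|\pi_{ij}\Omega f\|^2$. Finally, $|\pi_{ij}v|^2=|v_i|^2+|v_j|^2+|v_i+v_j|^2/(N-2)$, which gives $\sum_{i<j}\pi_{ij}=N\,\mathrm{Id}$ on $V$. Sum over $i<j$. ∎

**Lemma 4 (large velocities).** Let $\gamma+2s\ge0$. Give $(v,w)$ either the law $M\otimes M$ or the law of $(v_1,v_2)$ under $\sigma_N$. Let $P$ be the conditional expectation given $v$. For each $\varepsilon>0$ there are $R_\varepsilon,C_\varepsilon$, independent of $N$, such that for $R\ge R_\varepsilon$
$$\|1_{|v|>R}PF\|\le\varepsilon\|F\|+C_\varepsilon R^{-\gamma/2-s}\|h^{1/2}F\|.\tag{1}$$
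In case (C), also
$$\|1_{|v|>R}PGF\|\le\varepsilon\|F\|.\tag{2}$$

*Proof.* We have $P|w|^2\le2$. By the conditional Cauchy–Schwarz and Chebyshev inequalities, $\|P(1_{|w|>r}F)\|\le\sqrt2\,\|F\|/r$. Fix $r$ with $\sqrt2/r\le\varepsilon/3$. For $R\ge2r$, the set $D=\{|v|>R,\ |w|\le r\}$ lies in $\{|z|\ge R/2\}$.

Fix $x$ and $|z|$. Since $w=x-|z|\omega/2$, the section of $D$ in $\omega$ has measure at most $C(r/|z|)^{d-1}$. A spherical polynomial $y$ of degree at most $L$ satisfies $\|y\|_\infty^2\le C(1+L)^{d-1}\|y\|_2^2$. Hence $\Pi^{\rm lo}=\sum_{\ell\le a|z|}\Pi_\ell$ satisfies
$$\|1_D\Pi^{\rm lo}\|^2\le C(ar+2r/R)^{d-1}\le(\varepsilon/3)^2$$
for small $a=a(\varepsilon)>0$ and large $R$. It follows that
$$\|1_{|v|>R}PF\|\le\tfrac23\varepsilon\|F\|+\|1_{|z|\ge R/2}(1-\Pi^{\rm lo})F\|.$$
For $\ell>a|z|$ we have $|z|^\gamma\mu_\ell\ge ca^{2s}|z|^{\gamma+2s}$, and (1) follows. For (2), apply the last display to $GF$ and use $\sup_{\ell>aR/2}|\hat b_\ell|\to0$ as $R\to\infty$. ∎

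**Lemma 5.** For each $\ell$, the map $\phi\mapsto\Pi_\ell\phi_1$ is compact from $L^2(M)$ to $L^2(M\otimes M)$.

*Proof.* For $g\in O(d)$ let $R_gF(x,z)=F(x,gz)$. By the character formula for $\Pi_\ell$, and since $R_{-I}\Pi_\ell=(-1)^\ell\Pi_\ell$, we can write
$$\Pi_\ell=\int_{SO(d)}\chi_\ell(g)R_{-g}\,dg$$
with $\chi_\ell$ bounded.

Now $R_{-g}\phi_1=\phi(v')$, where $v'=\frac{1-g}2v+\frac{1+g}2w$. The vectors $v,v'$ are jointly Gaussian, each with law $M$, and their correlation matrix has norm $\varrho(g)=\|(1-g)/2\|$. We have $\varrho(g)<1$ unless $\det(1+g)=0$, which is a null condition on $SO(d)$. If $\phi$ is orthogonal to the polynomials of degree less than $n$, Mehler's formula gives
$$\|\Pi_\ell\phi_1\|^2=\langle\phi_1,\Pi_\ell\phi_1\rangle\le C_\ell\|\phi\|^2\int\varrho(g)^n\,dg.$$
The integral tends to $0$, so the map is a norm limit of finite-rank maps. ∎

## 3. Upper bounds

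**The case $\gamma+2s\ge0$.** Here $\gamma\ge-2$. Denote coordinates by superscripts. The trial functions $v^1$ and $v^1v^2$ show that $\lambda_T$ and $\lambda_B$ are finite. In case (C) with $\gamma=0$, they give
$$\lambda_T\le\mu_1<2,\qquad\lambda_B\le\mu_2<2.\tag{3}$$

For $\phi\in\mathcal H_\#$ define
$$g_\phi=N^{-1/2}\sum_i\phi(v_i)\quad(\#=B),\qquad g_\phi=\phi(v_1)\quad(\#=T).$$
Let $\|\phi\|=1$. By Lemma 1, $\int\phi_1\,d\sigma_N=O(1/N)$. If $\phi\in\mathcal H_B$, then $\phi_1\phi_2$ is orthogonal to $1,t,t^2,|p|^2$, so $\int\phi_1\phi_2\,d\sigma_N=O(N^{-2})$. Also, $\rho_2$ commutes with $h$. Thus, uniformly in $\phi$,
$$\mathcal E_N(g_\phi)\le(1+C/N)\,q_\#(\phi),\qquad\operatorname{Var}(g_\phi)=\int\phi^2\rho_1\,dM+O(1/N),\qquad\|g_\phi\|\le C.\tag{4}$$
By dominated convergence,
$$\limsup\Delta_N^{\rm sym}\le\lambda_B,\qquad\limsup\Delta_N\le\min(\lambda_B,\lambda_T).\tag{5}$$

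**The case $\gamma+2s<0$.** Fix a nonzero smooth function supported in $[0,1]$, and let $\varphi$ be its translate by $3N/4$. Take $f=\sum_i\varphi(|v_i|^2)$. The summands have disjoint supports, and $\sigma_N(f\ne0)\to0$ by Lemma 1. Hence for large $N$
$$\operatorname{Var}f\ge\frac N2\int\varphi(|v_1|^2)^2\,d\sigma_N.$$

On the support of $\varphi(|v_1|^2)$ we have $|v_1-v_2|\ge\sqrt N/3$. Moreover $\mu_\ell\le CN^s(1+\ell^2/N)$, and $\big|\nabla_\omega|v_1|^2\big|=|v_1\wedge v_2|\le\sqrt N|v_2|$. Using $P_1|v_2|^2\le2$, we get
$$\mathcal E_N(f)\le4N\|h_{12}^{1/2}\varphi(|v_1|^2)\|^2\le CN^{1+\gamma/2+s}\int(\varphi^2+\varphi'^2)(|v_1|^2)\,d\sigma_N.$$
The density of $y=|v_1|^2$ is proportional to $y^{d/2-1}(1-\frac y{N-1})^{d(N-2)/2-1}$. Its logarithmic derivative is bounded on $[3N/4,3N/4+1]$, uniformly in $N$. The two integrals above are therefore comparable, and
$$\Delta_N^{\rm sym}\le CN^{\gamma/2+s}.$$

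This proves the upper bounds in Theorem 3(a).

When $\gamma+2s<0$, we have $|v_i-v_j|^\gamma\ge(2N)^{\gamma/2+s}|v_i-v_j|^{-2s}$ on $\mathcal S_N$. The lower bound in that case thus follows from the lower bound for $\gamma=-2s$. **From now on we assume $\gamma+2s\ge0$.**

## 4. A dichotomy

Let $\delta_N$ denote either of the sequences $\Delta_N$ and $\Delta_N^{\rm sym}$. Let $\lambda_*$ be the corresponding right-hand side in (5).

We first recall the recursion of [CCL20]. Given $v_k$, the other velocities are $-v_k/(N-1)+\sqrt{T_k}\,y_j$, with $y$ uniform on $\mathcal S_{N-1}$ and
$$T_k=\frac{N(N-1-|v_k|^2)}{(N-1)^2}\in\Big[0,\frac N{N-1}\Big],\qquad\frac1N\sum_kT_k=1-\frac1{(N-1)^2}.$$
Apply the $(N-1)$-particle gap inequality in $y$ and sum over $k$. Each pair is counted $N-2$ times, and a symmetric $f$ is symmetric in $y$. So for $N\ge3$, and for $f$ in the class defining $\delta_N$,
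$$\mathcal E_N(f)\ge\frac{\delta_{N-1}}{N-1}\sum_k\int T_k^{\gamma/2}(f-P_kf)^2\,d\sigma_N.\tag{6}$$

**Lemma 6.** $\Delta_N>0$ for every $N\ge2$.

*Proof.* We have $\Delta_2=2^{\gamma+1}\inf_{\ell\ge1}\mu_\ell>0$. Fix $N\ge3$. By induction it suffices to bound the sum in (6) below by $c_N\|f\|^2$ for $f$ of mean zero.

*Step 1: the group $\mathcal G$ generated by $O(V_1)$ and $O(V_2)$ is $O(V)$.* The spaces $V_1,V_2$ have dimension at least $2$, span $V$, and are not orthogonal. Suppose $O(Y)\subset\mathcal G$ for a subspace $V_1\subset Y\ne V$. Choose $e\in V_2$ neither in $Y$ nor orthogonal to $Y$. The reflection along $e$ maps $Y$ to a different hyperplane $Y'$ of $Y^+=Y+\mathbb Re$, and so $O(Y')\subset\mathcal G$.

Apply $O(Y')$ and then $O(Y)$ to a unit normal of $Y$ in $Y^+$. This sweeps out a cap around that normal. Its orbit under $\mathcal G\cap O(Y^+)$ therefore contains a cap of fixed radius around each of its points, and is the whole unit sphere of $Y^+$. By conjugation $\mathcal G$ contains every reflection of $Y^+$, hence all of $O(Y^+)$. Iterating gives $\mathcal G=O(V)$.

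*Step 2: an unweighted inequality.* By Baire's theorem, one of the compact sets $(O(V_1)O(V_2))^n$ has an interior point. Finitely many of its translates cover $O(V)$, so one of these sets equals $O(V)$. For $g\in O(V_k)$ we have $\|f\circ g-f\|\le2\|f-P_kf\|$. Telescoping and averaging over $O(V)$ gives
$$\|f\|\le C_N\big(\|f-P_1f\|+\|f-P_2f\|\big).\tag{7}$$

*Step 3: the weights.* Let $D_k=\{T_k\le\varepsilon\}$ with $\varepsilon\le1/4$. Since $T_1+T_2\ge3/4$, we have $T_2\ge1/2$ on $D_1$. Also on $D_1$, all $v_j$ with $j\ge2$ lie within $\sqrt{N\varepsilon}$ of $-v_1/(N-1)$.

Given $v_2$, the set $D_1$ is therefore either empty or of diameter $O_N(\sqrt\varepsilon)$ in a sphere of positive dimension and radius at least $1$. So $\sup P_21_{D_1}\to0$ as $\varepsilon\to0$, and
$$\|1_{D_1}(f-P_1f)\|\le\|1_{D_1}f\|\le\|1_{D_2^c}(f-P_2f)\|+o(1)\|f\|.$$
The same holds with $1$ and $2$ exchanged. For small $\varepsilon$, (7) now gives $\|f\|\le C_N'\sum_{k=1,2}\|1_{D_k^c}(f-P_kf)\|$. On $D_k^c$ the weight $T_k^{\gamma/2}$ is bounded below. ∎

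Restrict $H_N$ to the mean-zero functions, and also to the symmetric ones if $\delta_N=\Delta_N^{\rm sym}$. Its spectral subspace for $[\delta_N,(1+N^{-2})\delta_N]$ is nonzero and invariant under permutations. It therefore contains a unit vector $f_N$ of one of two types:

* **type B:** $f_N$ is symmetric;
* **type T:** $f_N$ is odd under the exchange of $v_1$ and $v_2$.

Indeed, a non-symmetric element can be antisymmetrized in some pair of labels, which we then rename $1,2$. Only type B occurs when $\delta_N=\Delta_N^{\rm sym}$. Since $\delta_N$ is bounded by (5),
$$\mathcal E_N(f_N)\le(1+N^{-2})\delta_N,\qquad\|(H_N-\delta_N)f_N\|\le CN^{-2}.\tag{8}$$

**Lemma 7.** There is $\eta>0$ such that for large $N$
$$\sum_k\|P_kf_N\|^2\le\eta\quad\Longrightarrow\quad\delta_N\ge(1+\eta/N)\,\delta_{N-1}.$$

*Proof.* We choose an affine function $\tau(T)\le T^{\gamma/2}$ on $[0,\frac N{N-1}]$, and a number $\beta>0$.

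* If $0<\gamma<2$, take $\tau(T)=(\frac N{N-1})^{\gamma/2-1}T$ and $\beta=\gamma/2$.
* Otherwise $T^{\gamma/2}$ is convex. Take $\tau(T)=1+\frac\gamma2(T-1)$ and $\beta=1$.

In both cases $|\tau|\le C$, and $\frac1{N-1}\sum_k\tau(T_k)$ is a constant equal to $1+\beta/N+O(N^{-2})$. Moreover
$$\int\tau(T_k)(f-P_kf)^2d\sigma_N=\int\tau(T_k)\big(f^2-(P_kf)^2\big)d\sigma_N.$$
So (6) and (8) give
$$(1+N^{-2})\delta_N\ge\delta_{N-1}\Big(1+\frac{\beta-C\eta}N-O(N^{-2})\Big).$$
Take $\eta$ small. ∎

Call $N$ **visible** if $\sum_k\|P_kf_N\|^2>\eta$. The sequence $\delta_N$ is positive and bounded, while $\prod(1+\eta/N)$ diverges. So infinitely many $N$ are visible. At every other large $N$ the sequence increases. Hence
$$\liminf_{N\to\infty}\delta_N=\liminf_{N\to\infty,\ N\text{ visible}}\delta_N.\tag{9}$$

## 5. The marginals of $f_N$

Let $\#$ be the type of $f=f_N$. In type B put $\bar f=\sqrt Nf$. In type T let $\bar f$ be the average of $f$ over the permutations of the labels $2,\dots,N$. In both cases $\bar f$ is symmetric in these labels, and
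$$\|(H_N-\delta_N)\bar f\|\le CN^{-3/2}.\tag{10}$$

Put $F=P_{12}\bar f$. Then, in $L^2(\sigma_N)$,
$$\|F\|\le C,\qquad\|h^{1/2}F\|^2\le\mathcal E_N(f).\tag{11}$$
In type B these follow from Lemma 3 and from $\mathcal E_N(f)=N\|h_{12}^{1/2}f\|^2$. In type T they follow from convexity, which gives $\|h^{1/2}F\|^2\le\frac1{N-1}\sum_{j\ge2}\|h_{1j}^{1/2}f\|^2$.

Define
$$u=U_{\{1\}}[\bar f],\qquad U=U_{\{1,2\}}[\bar f]=\rho_2F,\qquad U^{(3)}=U_{\{1,2,3\}}[\bar f],\qquad W=W_{\{1,2\}}[\bar f].$$
Then $u\in\mathcal H_\#$. For type B this uses $\sum_jv_j=0$ and $\sum_j(|v_j|^2-1)=0$.

We claim that $\|u\|\le C$ and $\|W\|\le CN^{-1/2}$, and that in Gaussian $L^2$ norm
$$\begin{aligned}
U&=u_1+\theta u_2+W+O(1/N),\\
U^{(3)}&=u_1+\theta(u_2+u_3)+W_{12}+W_{13}+\theta W_{32}+O(1/N).
\end{aligned}\tag{12}$$

* In type B, Lemma 2 and symmetry give $\|W_J[\bar f]\|^2\le CN^{1-|J|}$ for $|J|\le3$, which proves the claim.
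* In type T, Lemma 2 and convexity give the same bound when $1\in J$, and $\|W_{\{2,3\}}[\bar f]\|^2\le CN^{-2}$. Oddness gives $W_{\{2\}}[f]=-u$ and $P_kf=0$ for $k\ge3$. Hence $W_{\{2\}}[\bar f]=-u/(N-1)$, and the claim follows.

We write $u^N,U^N$ when the dependence on $N$ matters.

**Lemma 8.** Consider a sequence of visible $N\to\infty$ for which one of the following holds:

1. $\gamma+2s>0$;
2. $\delta_N\to0$;
3. case (C) holds, $\gamma=0$ and $\delta_N\le\lambda_\#$.

Then there is $R$ such that $\|1_{|v|\le R}\,u^N\|^2\ge\eta/8$ for all large $N$ in the sequence.

*Proof.* In both types, visibility gives $\|P_1F\|^2\ge\eta/2$. We claim that for a suitable $R$, eventually
$$\|1_{|v_1|>R}P_1F\|^2\le\eta/4.$$
In cases 1 and 2 this follows from (1), (8) and (11). In case 3, applying $P_1$ to (10) gives
$$(2-\delta_N)P_1F=2P_1GF+O(N^{-3/2}),$$
and the claim follows from (2) and (3).

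Finally, $\|1_{|v|\le R}u\|^2=\int_{|v_1|\le R}\rho_1(P_1F)^2d\sigma_N$, and $\rho_1\to1$ uniformly on balls. ∎

## 6. Proof of Theorem 3

Take a sequence of visible $N$, all of the same type $\#$, along which $\delta_N\to\lambda$ and $u^N\rightharpoonup\phi\in\mathcal H_\#$ weakly. Every infinite set of visible indices contains such a sequence.

By (12), $U^N\rightharpoonup\Phi:=\phi_1+\theta\phi_2$. By (11) and Lemma 1, $Q(U^N)\le C\delta_N$. Since $h^{1/2}$ is closed,
$$h^{1/2}U^N\rightharpoonup h^{1/2}\Phi,\qquad Q(\Phi)\le C\lambda.\tag{13}$$

**Claim.** If $\lambda=0$, or if $s>0$ and $\gamma+2s>0$, then $\phi\ne0$.

By Lemma 5 and (12), $\Pi_\ell U^N\to\Pi_\ell\Phi$ strongly for each $\ell$. Let $\chi=1_{\{1/r\le|z|\le r\}}$. Then
$$\Big\|\chi\sum_{\ell>L}\Pi_\ell U^N\Big\|^2\le C_r(1+L)^{-2s}\delta_N.$$
Under either hypothesis it follows that $\chi U^N\to\chi\Phi$ strongly.

Now $u^N=E_2U^N$. For fixed $R$, the norm of the operator $1_{|v|\le R}E_2(1-\chi)$ tends to $0$ as $r\to\infty$, by Cauchy–Schwarz in $w$. Thus $1_{|v|\le R}u^N\to1_{|v|\le R}\phi$ strongly, and Lemma 8 proves the Claim.

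**Proof of (a).** Suppose $\lambda=0$. By (13), $\Phi$ is a function of $x$ and $|z|$ alone.

In type T this gives $\phi(v)=\phi(w)$ almost everywhere, so $\phi$ is constant.

In type B it gives $\phi\in\operatorname{span}\{1,v,|v|^2\}$. To see this, note that the property survives mollification of $\phi$. For smooth $\phi$ it says that $\nabla\phi(v)-\nabla\phi(w)$ is parallel to $v-w$. The Hessian is then a scalar matrix at every point, and the scalar is constant because $d\ge2$.

In both cases $\phi\in\mathcal H_\#$ forces $\phi=0$, contradicting the Claim. By (9) and Lemma 6, $\inf_N\Delta_N>0$. Together with Section 3 this proves (a). By (5) it also shows that
$$\lambda_B>0,\qquad\lambda_T>0.\tag{14}$$

**Proof of (b).** By (13) and (4), $g_\phi$ has finite energy. The definitions give
$$\mathcal E_N(f_N,g_\phi)=(2-\theta)\langle h^{1/2}U^N,h^{1/2}\Phi\rangle,\qquad\langle f_N,g_\phi\rangle=\langle u^N,\phi\rangle.$$
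Pass to the limit using (8) and (13). This gives $q_\#(\phi)=\lambda\|\phi\|^2$. Since $\phi\ne0$, we get $\lambda\ge\lambda_\#\ge\lambda_*$. Now (9) and (5) show that $\delta_N\to\lambda_*$. ∎

## 7. Proof of Theorem 1

Assume (C) and $\gamma\ge0$. Put $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\langle v,w\rangle=(1+|v|^2+|w|^2)^{1/2}$. For functions of one and of two velocities write
$$\|\psi\|_{(p)}=\|\langle v\rangle^p\psi\|,\qquad\|\Psi\|_{(p)}=\|\langle v,w\rangle^p\Psi\|.$$
The weight $\langle v,w\rangle$ commutes with $h$ and is at most $\langle v\rangle\langle w\rangle$. Hence
$$\|h\psi_1\|_{(p)}\le C_p\|\psi\|_{(p+\gamma)}\qquad(p\ge0).\tag{15}$$
Define
$$L_\#\psi=2E_2h(\psi_1+\theta\psi_2),\qquad\nu(v)=2\int|v-w|^\gamma M(dw)\asymp\langle v\rangle^\gamma.$$

**Lemma 9.**

(i) $L_\#$ is self-adjoint on $\{\|\psi\|_{(\gamma)}<\infty\}$ and is the operator of $q_\#$. Moreover $\|\psi\|_{(\gamma)}\le C(\|L_\#\psi\|+\|\psi\|)$.

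(ii) There is $\Lambda>\lambda_\#$ such that, on the spectral subspace $\mathcal K$ of $L_\#$ for $[0,\Lambda]$, one has $\|\psi\|_{(p)}\le C_p\|\psi\|$ for every $p\ge0$.

*Proof.* Write $L_\#=\nu-K$, where
$$K\psi=2E_2GX-2\theta E_2(|z|^\gamma\psi_2),\qquad X=|z|^\gamma(\psi_1+\theta\psi_2).$$
For $n\ge1$ let $m=\min(\langle v\rangle,n)^p$. We show that for every $\varepsilon>0$, uniformly in $n$,
$$\|mK\psi\|\le\varepsilon\|m\nu\psi\|+C_{\varepsilon,p}\|\psi\|.\tag{16}$$

The second term of $K\psi$ is bounded pointwise by $C\langle v\rangle^\gamma\|\psi\|$, so it satisfies (16). The first term contributes at most $C_{R,p}\|\psi\|$ on $\{|v|\le R\}$, by Cauchy–Schwarz in $w$.

For $|v|>R$, put $\tilde m=\min(\langle v,w\rangle,n)^p$. This weight commutes with $G$ and satisfies $m\le\tilde m\le m\langle w\rangle^p$. Since $G$ preserves positivity, $|mE_2GX|\le E_2G(\tilde m|X|)$. Also $\|\tilde mX\|\le C_p\|m\nu\psi\|$. So (2), with $R$ large, completes the proof of (16).

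With $p=0$, (16) and the Kato–Rellich theorem give the self-adjointness and the estimate in (i). The operator of $q_\#$ is a self-adjoint extension of $L_\#$, so the two coincide.

For (ii), choose $\lambda_\#<\Lambda<\Lambda'<\lim_{|v|\to\infty}\nu(v)$. This is possible: the limit is infinite for $\gamma>0$, and for $\gamma=0$ it equals $2$ and (3) applies. Let $A\le n^p$ be the supremum of $\|m\psi\|$ over unit vectors $\psi\in\mathcal K$. For such $\psi$ we have $\|mL_\#\psi\|\le\Lambda A$. By (16),
$$(1-\varepsilon)\|m\nu\psi\|\le\Lambda A+C_{\varepsilon,p}.$$
Since $\nu\ge\Lambda'$ outside a ball, $\|m\nu\psi\|\ge\Lambda'\|m\psi\|-C_p$. Choose $\varepsilon$ with $(1-\varepsilon)\Lambda'>\Lambda$. Then $A$ is bounded independently of $n$. Let $n\to\infty$. ∎

The space $\mathcal H_\#$ reduces $L_\#$, because its orthogonal complement lies in the kernel.

**Upper bound.** By Lemma 9(ii) there are unit vectors $\phi\in\mathcal H_\#$ with $q_\#(\phi)$ arbitrarily close to $\lambda_\#$ and $\|\phi\|_{(2)}\le C$. For them Lemma 1 gives $\int\phi^2\rho_1\,dM\ge1-C/N$. By (4), $\delta_N\le\lambda_*+C/N$.

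**Lower bound at visible indices.** Let $N$ be large and visible, and put $\lambda=\delta_N$. We show that $\lambda\ge\lambda_\#-C/N$, where $\#$ is the type of $f_N$. We may assume $\lambda\le\lambda_\#$. Then $\|u\|^2\ge\eta/8$ by Lemma 8.

*Step 1: equations for the marginals.* Taking marginals in (10) and using Lemma 2, we obtain in Gaussian $L^2$ norm
$$\lambda u=2E_2h_{12}U+O(N^{-3/2}),\tag{17}$$
$$\lambda U=\frac2{N-1}h_{12}U+\frac{2(N-2)}{N-1}E_3(h_{13}+h_{23})U^{(3)}+O(N^{-3/2}).\tag{18}$$
By (12), (15) and (17), every $\psi$ in the domain of $L_\#$ satisfies
$$\langle u,(L_\#-\lambda)\psi\rangle=-2\langle W,h\psi_1\rangle+O(N^{-1})\|\psi\|_{(\gamma)}.\tag{19}$$
We know that $\|W\|\le CN^{-1/2}$. The next two steps prove
$$\|W\|_{(-2)}\le C/N.\tag{20}$$

*Step 2: the part of $W$ in $\mathcal H_\#\otimes\mathcal H_B$.* Let $W'$ be the projection of $W$ onto this space. Let $\Psi$ lie in it, with $\|\Psi\|_{(\gamma)}<\infty$. Then $\langle U,\Psi\rangle=\langle W,\Psi\rangle$.

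The function $h_{13}\Psi_{12}$ is orthogonal to all functions of $(v_1,v_3)$ and to all functions of $v_2$ alone. By (12), and by exchanging the labels $1$ and $3$,
$$2\langle U^{(3)},h_{13}\Psi_{12}\rangle=2\langle W_{12},h_{13}(\Psi_{12}+\theta\Psi_{32})\rangle+O(N^{-1})\|\Psi\|_{(\gamma)}.$$
The main term equals $\langle W,(L_\#\otimes1)\Psi\rangle$. In the same way,
$$2\langle U^{(3)},h_{23}\Psi_{12}\rangle=\langle W,(1\otimes L_B)\Psi\rangle+O(N^{-1})\|\Psi\|_{(\gamma)}.$$
Put $\mathbb L=L_\#\otimes1+1\otimes L_B$. Testing (18) against $\Psi$ gives
$$|\langle W,(\mathbb L-\lambda)\Psi\rangle|\le CN^{-1}\|\Psi\|_{(\gamma)}.$$

On $\mathcal H_\#\otimes\mathcal H_B$ we have $\mathbb L-\lambda\ge\lambda_B>0$, by (14). The two summands of $\mathbb L$ commute and are nonnegative. So Lemma 9(i), applied in each variable, gives $\|\Psi\|_{(\gamma)}\le C\|(\mathbb L-\lambda)\Psi\|$ on the domain of $\mathbb L$ in this space. Choosing $\Psi=(\mathbb L-\lambda)^{-1}W'$ yields $\|W'\|\le C/N$.

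*Step 3: the rest of $W$.* Let $Z$ be the projection in $L^2(M)$ onto the span of the components of $v$ and of $|v|^2-1$. For $\xi$ in this span, $\sum_j\xi(v_j)=0$ on $\mathcal S_N$. Multiply by $\bar f$ and take the first marginal:
$$\xi u+(N-1)E_2(\xi_2U)=0.$$
Subtracting the mean gives
$$E_2(\xi_2W)=-\frac{\xi u-\langle\xi,u\rangle}{N-1}.$$
Hence $\|(1\otimes Z)W\|_{(-2)}\le C/N$ and $\|(Z\otimes Z)W\|\le C/N$.

In type T, $W-W'=(1\otimes Z)W$. In type B, $W$ is symmetric and $W-W'=(1\otimes Z+Z\otimes1-Z\otimes Z)W$. This proves (20).

*Step 4: the eigenvalue.* Split $u=u'+u''$ with $u'\in\mathcal K$ and $u''\perp\mathcal K$. Both parts lie in $\mathcal H_\#$.

First take $\psi=(L_\#-\lambda)^{-1}u''$ in (19). Lemma 9(i) gives $\|\psi\|_{(\gamma)}\le C\|u''\|$, so $\|u''\|\le CN^{-1/2}$. Thus $\|u'\|\ge c>0$ for large $N$.

Now take $\psi=u'$. By (15), (20) and Lemma 9(ii),
$$(\lambda_\#-\lambda)\|u'\|^2\le\langle u,(L_\#-\lambda)u'\rangle\le\frac CN\|u'\|_{(\gamma+2)}\le\frac CN\|u'\|.$$
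Therefore $\lambda\ge\lambda_\#-C/N$.

**Lower bound at all indices.** We have shown that $\delta_N\ge\lambda_*-C/N$ for all large visible $N$. Suppose $N$ is large and not visible, and that this bound holds at $N-1$. Since $\lambda_*>0$, Lemma 7 gives
$$\delta_N\ge\Big(1+\frac\eta N\Big)\Big(\lambda_*-\frac C{N-1}\Big)\ge\lambda_*-\frac CN.$$
Start the induction at a large visible index, and enlarge $C$ to cover the smaller indices. Together with (14), this proves Theorem 1. ∎

## 8. Proof of Theorem 2

Here $h=|z|(1-\Pi_0)$. Rescaling velocities multiplies $\lambda_B$ and $\lambda_T$ by the same factor, so we take $M$ to be the standard Gaussian on $\mathbb R^3$. Write $E$ for Gaussian expectation, and put $a=E|v|=\sqrt{8/\pi}$. Then
$$E|v|^{-1}=a/2,\qquad E|v|^3=4a,\qquad E|v|^5=24a,\qquad\nu_0:=\nu(0)=2a.$$

*Step 1: $\lambda_B<0.7\,\nu_0$.* The Sonine polynomials
$$p_2=|v|^4-10|v|^2+15,\qquad p_3=|v|^6-21|v|^4+105|v|^2-105$$
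are orthogonal elements of $\mathcal H_B$, with squared norms $120$ and $5040$. Take $\phi=p_2+tp_3$. Put $e=(|v|^2+|w|^2)/2$ and $y=x\cdot z$, so that $|v|^2=e+y$ and $|w|^2=e-y$. Up to a function of $e$,
$$\phi_1+\phi_2=2(1-21t+3te)\,y^2.$$

The variance of $y^2$ in $\omega$ is $\frac4{45}|x|^4|z|^4$, and $\frac{16}{45}E(|x|^4|z|^5)=128\sqrt2\,a$. Under $M\otimes M$ tilted by the homogeneous weight $|x|^4|z|^5$, the variable $e$ has a Gamma law with mean and variance $15/2$. Hence
$$\frac{q_B(\phi)}{\|\phi\|^2}=\frac{8\sqrt2}{15}\,\nu_0\,\frac{(1+\frac32t)^2+\frac{135}2t^2}{1+42t^2}.$$
At $t=-1/20$ this equals $\frac{8\sqrt2}{15}\cdot\frac{1639}{1768}\,\nu_0<0.6993\,\nu_0$.

*Step 2: two consequences of the formula $|z|=c\int_0^\infty(1-e^{-r|z|^2})r^{-3/2}dr$.* First, Gaussian kernels are positive definite. So $E(|z|\phi_1\phi_2)\le0$ for every $\phi\in\mathcal H_T$.

Second,
$$\int e^{-r|v-w|^2}M(dw)=(1+2r)^{-3/2}e^{-r|v|^2/(1+2r)},$$
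so $\nu$ is a concave function of $|v|^2$. Apply Jensen's inequality to a centred Gaussian vector $v'$ with covariance $|v|^2I/3$:
$$\nu(v)\ge E\nu(v')=\nu_0\sqrt{1+|v|^2/3}\ge\nu_0(0.7+0.4|v|).$$
The last step is Cauchy–Schwarz, since $0.7^2+3(0.4)^2\le1$.

*Step 3: a lower bound on $\lambda_T$.* Let $\phi\in\mathcal H_T$. Let $Z$ now project onto the span of the components of $v$ and of $|v|^2-3$. A unit vector in this span has the form
$$\xi=k\cdot v+k_0(|v|^2-3)/\sqrt6,\qquad|k|^2+k_0^2=1.$$
The function $\tilde\xi=\xi+k_0/\sqrt6$ satisfies $\langle\phi,\tilde\xi\rangle=\langle\phi,\xi\rangle$. The moments above give $E(\tilde\xi^2/|v|)=a/3$. By Cauchy–Schwarz,
$$E(|v|\phi^2)\ge\frac3a\|Z\phi\|^2.$$
Since $1.2/a>0.7$, Step 2 gives
$$E(\nu\phi^2)\ge0.7\,\nu_0\big(\|\phi\|^2+\|Z\phi\|^2\big).$$

The functions $\phi_1+\phi_2$ and $\phi_1-\phi_2$ are even and odd in $\omega$ respectively. Using Steps 1 and 2,
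$$\begin{aligned}
2q_T(\phi)&=q_B(\phi)+E\big(|z|(\phi_1-\phi_2)^2\big)\ \ge\ q_B(\phi)+E(\nu\phi^2)\\
&\ge\lambda_B\big(\|\phi\|^2-\|Z\phi\|^2\big)+0.7\,\nu_0\big(\|\phi\|^2+\|Z\phi\|^2\big)\\
&\ge(\lambda_B+0.7\,\nu_0)\|\phi\|^2.
\end{aligned}$$
Thus $\lambda_T\ge(\lambda_B+0.7\nu_0)/2>\lambda_B$. Theorem 1 now gives $\Delta_N=\lambda_B+O(1/N)$. ∎
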